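\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Belyi's theorem with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that a curve over $\Qbar$ has a Belyi map with good reduction at $p$ if and only if it has a smooth model at $p$ over a number field in which $p$ is unramified. The map can be chosen to send one given \'etale divisor to the cusps and to keep another away from them. We deduce that the Galois group of the maximal extension of $\Q$ unramified at $p$ acts faithfully on the three-point covers with good reduction at $p$. We also deduce that the tame Belyi theorem in characteristic $p$ extends to Witt vectors of any finite length. Finally, we show that the main theorem is false for $p=2$.
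\end{abstract}

\maketitle

\section{Introduction and statement of results}

We prove Belyi's theorem over the local ring $\Z_{(p)}$ for every odd prime $p$. We give one application to the Galois action on three-point covers and one to deformations of curves in characteristic $p$.

\subsection{Belyi maps with good reduction}
Let $X$ be a smooth projective connected curve over $\Qbar$. A \emph{Belyi map} on $X$ is a finite morphism $X\to\PP^1_{\Qbar}$ whose branch points lie in $\mcB=\{0,1,\infty\}$. By Belyi's theorem \cite{Bel1}, there always is one.

Let $p$ be a prime number. For a number field $K$, put $O_{K,p}=O_K\otimes\Z_{(p)}$. Let $U$ be the complement of the sections $0,1,\infty$ in $\PP^1_\Z$. We say that a Belyi map has \emph{good reduction at $p$} if it is the base change to $\Qbar$ of a finite morphism $\mcX\to\PP^1_{O_{K,p}}$ which is \'etale over $U$, where $K$ is a number field and $\mcX$ is a smooth curve over $O_{K,p}$. This is a condition at all primes above $p$. The reductions of such a map are tame three-point covers in characteristic $p$.

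The existence of such a map restricts $X$ in two ways. The curve has good reduction at $p$, and, by work of Grothendieck and Beckmann \cite{SGA1,Bec}, it is defined over a field in which $p$ is unramified. In the other direction, a Belyi map has good reduction at every prime larger than its degree. For a given curve this says nothing about the small primes, and the known proofs of Belyi's theorem give no control over them. Our main result is that, for odd $p$, there is no further obstruction.

\begin{thm}\label{main}
Let $p$ be an odd prime and let $X$ be a smooth projective connected curve over $\Qbar$. The following are equivalent.
\begin{enumerate}
\item The curve $X$ admits a Belyi map with good reduction at $p$.
\item The curve $X$ has a smooth model over $O_{K,p}$ for some number field $K$ in which $p$ is unramified.
\end{enumerate}
\end{thm}

The implication from (1) to (2) is classical. The converse is the case $S=Z=\emptyset$ of the following statement about arithmetic surfaces.

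\begin{thm}\label{main2}
Let $p$ be an odd prime, let $K$ be a number field in which $p$ is unramified, and let $\mcX$ be a smooth curve over $O_{K,p}$. Let $S$ and $Z$ be disjoint closed subschemes of $\mcX$ which are finite \'etale over $O_{K,p}$. Then there are an extension $L/K$ of $2$-power degree, unramified above $p$, and a finite morphism
\[ f:\mcX\otimes O_{L,p}\longrightarrow \PP^1_{O_{L,p}} \]
which is \'etale over $U$, maps $S$ into $\mcB$, and maps $Z$ into $U$.
\end{thm}

Our starting point was Javanpeykar's polynomial bound for the Arakelov invariants of a curve in terms of its Belyi degree \cite{Jav}. In his proof a Belyi map is extended to a finite cover of the projective line over a ring of integers. The branch locus of that cover may have vertical components at all primes up to the degree \cite[Theorem 4.3.2]{Jav}, and their contribution has to be estimated. Theorem \ref{main} determines the odd primes at which such components occur for every Belyi map on a given curve.

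\begin{rem}
Criteria for the good reduction of a \emph{given} cover, in terms of its monodromy group and field of definition, are due to Grothendieck, Fulton, Raynaud and Obus; see \cite{SGA1,Ful,Ray,Obus}, and see \cite{Wew} for the structure of bad reduction. Zapponi \cite{Zap} used good reduction to bound the Belyi degree from below.

Other refinements of Belyi's theorem concern the generic fibre. Mochizuki \cite{Moc} and Scherr and Zieve \cite{SZ} constructed Belyi maps which keep prescribed points away from $\mcB$; Theorem \ref{main2} is an integral analogue of their results. Buonerba \cite{Buo} recently constructed Belyi maps with bounded ramification indices. Conditions on these indices do not by themselves give good reduction. To our knowledge, Theorem \ref{main} was not known for any prime $p$.
\end{rem}

\subsection{Outline of proof}
Belyi's algorithm first moves all branch points into $\PP^1(\Q)$ and then removes them one by one. For the result to have good reduction, the branch points must be distinct modulo $p$ at every stage. There are two difficulties. A map which removes one point may bring two others together modulo $p$. Moreover, $\PP^1(\F_p)$ has room for only $p+1$ rational branch points.

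To overcome the first difficulty we use maps of the form $(x-z)^nP(x)^c$, where
\[ n\equiv 1,\quad c\equiv 0 \pmod{\#k-1} \]
for a large finite field $k$ of characteristic $p$. Such a map sends all roots of $P$ to $0$, and yet its reduction acts on the other elements of $k$ as a translation. Its critical points modulo $p$ depend only on the classes of $n$ and $c$ modulo $p$, and these classes remain at our disposal; see Lemma \ref{basic}. Products with large exponents are the tool of both of Belyi's proofs \cite{Bel1,Bel2}. The new point is the choice of the exponents.

To overcome the second difficulty we use a tower $\Q=F_0\subset F_1\subset\dots\subset F_m$ of quadratic extensions in which $p$ is inert. The residue field of $F_m$ is large, so there is room to make all branch points $F_m$-rational; see Section \ref{rational}. In Section \ref{tower} we exchange a point of $F_j$ for two points of $F_{j-1}$, and we remove these two completely before we return to any other point. The small residue fields therefore never become crowded. At the bottom of the tower the exponents are dictated by the point to be removed. We obtain the required congruences there by first moving the point $\ell$-adically, for the primes $\ell$ dividing $\#k-1$; see Lemma \ref{approx}.

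Theorems \ref{main} and \ref{main2} are proved in Section \ref{proofs}.

\subsection{The Galois action on covers with good reduction}
The best known consequence of Belyi's theorem is that $\Gal(\Qbar/\Q)$ acts faithfully on three-point covers. Let $\Q^{(p)}$ be the maximal extension of $\Q$ unramified at $p$, so that $\Gal(\Q^{(p)}/\Q)$ is the fundamental group of $\Spec\Z_{(p)}$. The following theorem is the corresponding statement over this base.

\begin{thm}\label{galois}
Let $p$ be an odd prime. The kernel of the action of $\Gal(\Qbar/\Q)$ on the isomorphism classes of Belyi maps with good reduction at $p$ is $\Gal(\Qbar/\Q^{(p)})$. Equivalently, the fields of moduli of these maps generate $\Q^{(p)}$.
\end{thm}

\subsection{Belyi's theorem over truncated Witt vectors}
Every curve over $\Fbar_p$ is a tame three-point cover. This is due to Sa\"idi \cite{Sai} for odd $p$, and to Sugiyama and Yasuda \cite{SY} and Anbar and Tutdere \cite{AT} for $p=2$; see \cite{KLW} for finite fields. A tame three-point cover has a unique lift to the ring $W$ of Witt vectors of $\Fbar_p$, and this gives a lift of the curve. We show that these rigid lifts are dense among all lifts.

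\begin{thm}\label{witt}
Let $p$ be an odd prime and let $n\geq 1$. Every smooth curve over $W/p^n$ is the reduction modulo $p^n$ of the lift to $W$ of a tame three-point cover of $\PP^1_{\Fbar_p}$.
\end{thm}

The case $n=1$ is Sa\"idi's theorem.

\subsection{The prime two}
The hypothesis that $p$ is odd cannot be dropped.

\begin{prop}\label{two}
The elliptic curve $y^2+xy=x^3+1$ over $\Q$ has good reduction at $2$, but it admits no Belyi map with good reduction at $2$.
\end{prop}

\begin{rem}
We treat one prime at a time. Our exponents are prime to $p$ and divisible by $\#k-1$, and for two different primes these requirements can conflict. We do not know whether Theorem \ref{main} holds for every finite set of odd primes simultaneously, or whether one can take $L=K$ in Theorem \ref{main2}. We make no attempt to bound the degree of $f$.
\end{rem}

\subsection*{Conventions}
A smooth curve over a ring is a smooth projective scheme over it with geometrically connected fibres of dimension one. Number fields are subfields of $\Qbar$. The set of branch points of a map $f$ is denoted by $\Br(f)$. The prime $p$ is odd, except in Theorem \ref{groth} and Section \ref{sectwo}.

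\section{Good reduction of three-point covers}

In this section we recall what we need about the reduction of covers, and we prove the classical half of Theorem \ref{main}. We then introduce the fields and the polynomials used in the other half.

\subsection{Lifting and reducing covers}

\begin{thm}[Grothendieck]\label{groth}
Let $A$ be a complete discrete valuation ring of characteristic zero with residue field $\Fbar_p$.
\begin{enumerate}
\item Passing to the special fibre is an equivalence between the finite \'etale covers of $U_A$ and the finite \'etale covers of $U_{\Fbar_p}$ which are tamely ramified over $\mcB$.
\item The normalization of $\PP^1_A$ in a finite \'etale cover of $U_A$ is smooth over $A$. The preimage of $\mcB$ is a union of pairwise disjoint sections. The ramification index along each of them is prime to $p$ and is the same on both fibres.
\end{enumerate}
\end{thm}
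\begin{proof}
See \cite[Expos\'e XIII]{SGA1} or \cite[Sections 3 and 4]{Ful}. Tameness along $\mcB$ over $A$ is automatic, because the generic points of these sections have characteristic zero.
\end{proof}

\begin{lem}\label{purity}
Let $\mcX$ be a smooth curve over $O_{K,p}$ and let $f:\mcX\to\PP^1_{O_{K,p}}$ be finite. If the generic fibre of $f$ is a Belyi map and the closed fibres of $f$ are separable, then $f$ is \'etale over $U$.
\end{lem}
\begin{proof}
The hypotheses say that $f$ is \'etale over every point of codimension one of $U_{O_{K,p}}$. Apply the purity of the branch locus \cite[Expos\'e X, Th\'eor\`eme 3.1]{SGA1}.
\end{proof}

The next proposition is the argument behind Beckmann's theorem \cite{Bec}.

\begin{prop}\label{necessary}
Let $f:X\to\PP^1_{\Qbar}$ be a Belyi map with good reduction at $p$. Then $(X,f)$ is defined over a number field $K$ in which $p$ is unramified, and $X$ has a smooth model over $O_{K,p}$.
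\end{prop}
\begin{proof}
Choose a point $x$ of $X$ above $-1$. The triple $(X,f,x)$ has no non-trivial automorphisms. Hence it has a model over its field of moduli $K$, and its model over any field is unique.

Choose an embedding of $\Qbar$ into an algebraic closure of $K_0=W[1/p]$. The good model of $f$ gives a finite \'etale cover of $U_A$ for a finite extension $A$ of $W$. By Theorem \ref{groth}, applied to $A$ and to $W$, this cover comes from $U_W$. Since $-1\in U(W)$, the point $x$ is then $W$-rational. Thus $(X,f,x)$ has a model over $K_0$, and the corresponding inertia group fixes $K$. The embedding was arbitrary, so $p$ is unramified in $K$.

Let $\mcX$ be the normalization of $\PP^1_{O_{K,p}}$ in the function field of the $K$-model. Normalization commutes with base change along each of the regular homomorphisms $O_{K,p}\to W$. By the uniqueness of models and Theorem \ref{groth}, each of these base changes of $\mcX$ is smooth. Therefore $\mcX$ is smooth.
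\end{proof}

\subsection{A tower of quadratic fields}\label{setup}
Fix a place $v$ of $\Qbar$ above $p$, with residue field $\Fbar_p$. A bar denotes reduction at $v$. A finite subset of $\PP^1(\Qbar)$ is \emph{separated} if its elements have distinct reductions.

For $j\geq0$, let $k_j$ be the subfield of $\Fbar_p$ with $p^{2^j}$ elements. Fix an integer $m\geq1$ and a finite field $k$ with $k_m\subset k\subset\Fbar_p$; they will be specified in Section \ref{proofs}. Put
\[ M=\#k-1. \]
The integer $M$ is even and prime to $p$. In particular, we may prescribe an integer modulo $p$ and modulo a power of $M$ independently.

\begin{lem}\label{fields}
There is a tower $\Q=F_0\subset F_1\subset\dots\subset F_m$ of quadratic extensions such that $p$ is inert in $F_m$ and every prime dividing $M$ ramifies in $F_1$.
\end{lem}
\begin{proof}
Let $\delta$ be the product of the primes dividing $M$ and of one more prime, not dividing $pM$. By Dirichlet's theorem we can choose the last prime so that $\delta$ is not a square modulo $p$. Put $F_1=\Q(\sqrt\delta)$. To obtain $F_{j+1}$, adjoin to $F_j$ the square root of a $p$-integral element whose reduction is not a square in $k_j$.
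\end{proof}

We fix such a tower, and write $F=F_m$ and $O_j=O_{F_j,p}$. Then $O_j$ is a discrete valuation ring with residue field $k_j$.

\begin{defn}
A non-constant function $f\in F(x)$ is \emph{good} if it extends to a finite endomorphism of $\PP^1_{O_m}$ whose special fibre $\bar f$ is separable.
\end{defn}

Good functions are closed under composition and commute with the reduction of points.

\begin{lem}\label{basic}
Let $P\in O_j[x]$ be monic, and let $z\in O_j$ satisfy $\bar P(\bar z)\neq0$. Let $n$ and $c$ be positive integers such that $p\nmid n$, $n\equiv1 \pmod M$ and $c\equiv0\pmod M$. Put
\[ h=(x-z)^nP^c,\qquad Q=nP+c(x-z)P'. \]
Then $h$ is good, and every branch point of $h$ is $0$, $\infty$ or the value of $h$ at a root of $Q$. Moreover,
\[ \bar h(x)=x-\bar z\qquad\text{for all }x\in k\text{ with }\bar P(x)\neq0. \]
\end{lem}
\begin{proof}
The polynomial $h$ is monic, and $\bar h$ is separable because it has a zero of order $n$ at $\bar z$. The statement on branch points follows from $h'=(x-z)^{n-1}P^{c-1}Q$. The last statement holds because $k^\times$ has order $M$.
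\end{proof}

\section{Belyi maps for points in the tower}\label{tower}

The goal of this section is to send points of $F$ into $\mcB$ while keeping track of the reductions of all the other points. The result is Theorem \ref{descent}, which we prove by induction along the tower.

\subsection{Transparent maps}

\begin{defn}
A \emph{Belyi self-map} is a good function $\beta\in F(x)$ with $\Br(\beta)\subset\mcB$ and $\beta(\mcB)\subset\mcB$. Let $\F_p\subset Y\subset k$. We say that $\beta$ is \emph{transparent off $Y$} if there is a $\gamma\in\PGL_2(\F_p)$ such that $\bar\beta(x)=\gamma(x)$ for all $x\in k-Y$. We then say that $\beta$ \emph{induces} $\gamma$.
\end{defn}

Belyi self-maps are closed under composition. The six automorphisms of $\PP^1$ which permute $\mcB$ are Belyi self-maps, transparent off $\F_p$.

Let $1\leq j\leq m$. When we work with $F_j$, we write $\alpha^*$ for the conjugate of $\alpha\in F_j$ over $F_{j-1}$. For $\alpha\in O_j$, the reduction $\bar\alpha^*$ of $\alpha^*$ is the conjugate of $\bar\alpha$ over $k_{j-1}$.

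\begin{defn}
A finite set $A\subset O_j$ is \emph{of level $j$} if the $2\#A$ elements $\bar\alpha$ and $\bar\alpha^*$, for $\alpha\in A$, are distinct. They then lie in $k_j-k_{j-1}$. We let $Y(A)$ be the union of $k_{j-1}$ and these elements.
\end{defn}

\begin{thm}\label{descent}
Let $A$ be a set of level $j$, where $1\leq j\leq m$. Then there is a Belyi self-map $\beta\in F_{j-1}(x)$ which maps $A$ into $\mcB$ and is transparent off $Y(A)$.
\end{thm}

The proof is completed at the end of this section. We begin with a formal reduction.

\begin{lem}\label{compose}
Let $A=A_0\sqcup A_1$ be of level $j$. Let $\beta_0\in F_{j-1}(x)$ be a Belyi self-map which maps $A_0$ into $\mcB$ and is transparent off $Y(A_0)$. Then $\beta_0(A_1)$ is of level $j$. If Theorem \ref{descent} holds for $\beta_0(A_1)$, then it holds for $A$.
\end{lem}
\begin{proof}
Let $\beta_0$ induce $\gamma$. For $\alpha\in A_1$ we have $\beta_0(\alpha)^*=\beta_0(\alpha^*)$, and the reductions of $\beta_0(\alpha)$ and $\beta_0(\alpha)^*$ are $\gamma(\bar\alpha)$ and $\gamma(\bar\alpha^*)$. Since $\gamma$ permutes $k-k_{j-1}$, the set $\beta_0(A_1)$ is of level $j$, and $\gamma$ maps $k-Y(A)$ into $k-Y(\beta_0(A_1))$. If $\beta_1$ is the map for $\beta_0(A_1)$, then $\beta_1\circ\beta_0$ is the map for $A$.
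\end{proof}

Thus, for each $j$, it suffices to prove the theorem for $A=\{\alpha\}$. By the case $A_0=\emptyset$, we may also replace $\alpha$ by its image under any Belyi self-map over $\Q$ which is transparent off $\F_p$.

\subsection{Belyi's functions}
Let $a$ and $b$ be integers such that $p\nmid ab(a+b)$. Put
\[ \mu=\frac a{a+b},\qquad \psi_{a,b}(x)=\frac{x^a(1-x)^b}{\mu^a(1-\mu)^b}. \]
The denominator is a $p$-adic unit and $p\nmid a$, so $\psi_{a,b}$ is good. It maps $\mcB$ into $\{0,\infty\}$. Its only critical point outside $\mcB$ is $\mu$, and $\psi_{a,b}(\mu)=1$. Hence it is a Belyi self-map. For $x\in k-\F_p$ we have
\begin{equation}\label{psi}
\bar\psi_{a,b}(x)=
\begin{cases}
x/\bar\mu & \text{if }(a,b)\equiv(1,0)\pmod M,\\
(1-x)/(1-\bar\mu) & \text{if }(a,b)\equiv(0,1)\pmod M.
\end{cases}
\end{equation}

\begin{lem}\label{pgl}
Every element of $\PGL_2(\F_p)$ is induced by a Belyi self-map over $\Q$ which is transparent off $\F_p$.
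\end{lem}
\begin{proof}
The induced elements form a subgroup, since they are closed under composition and $\PGL_2(\F_p)$ is finite. In the first case of (\ref{psi}) we can give $\bar\mu$ any value in $\F_p-\{0,1\}$. So the subgroup contains all scalings, as well as $1-x$ and $1/x$. These generate $\PGL_2(\F_p)$.
\end{proof}

\subsection{Points of level one}
A prime $\ell$ dividing $M$ ramifies in $F_1$. We write $|\cdot|_\ell$ for the unique extension of the $\ell$-adic absolute value to $F_1$.

\begin{lem}\label{approx}
Let $\{\alpha\}$ be of level $1$ and let $\eta>0$. There is a Belyi self-map $\beta\in\Q(x)$, transparent off $\F_p$, such that $\xi=\beta(\alpha)$ satisfies $\bar\xi+\bar\xi^*=0$ and
\[ |\xi-1|_\ell<\eta,\qquad \left|\frac{\xi^*-1}{\xi-1}-1\right|_\ell<\eta\qquad\text{for all primes }\ell\mid M. \]
\end{lem}
\begin{proof}
Choose positive integers $b_1,b_2,\dots$ with $b_i\equiv1\pmod p$ and $M^i\mid b_i$. For $b=b_i$, put
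\[ \theta_i(x)=1-\frac1{\psi_{1,b}(x)}=1-\frac1{(1+b)x}\left(\frac{b}{(1+b)(1-x)}\right)^b. \]
This is a Belyi self-map, transparent off $\F_p$. By (\ref{psi}) it induces $\tau(x)=1-1/(2x)$, which does not depend on $i$.

Let $u\in F_1-\{0,1\}$ and $\ell\mid M$. We claim that, $\ell$-adically as $i\to\infty$,
\begin{equation}\label{limits}
\theta_i(u)\longrightarrow1,\qquad \frac{\theta_i(u^*)-1}{\theta_i(u)-1}=\frac u{u^*}\left(\frac{1-u}{1-u^*}\right)^{b_i}\longrightarrow\frac u{u^*}.
\end{equation}
The first limit holds because $|b_i|_\ell\to0$. For the second, note that $(1-u)/(1-u^*)$ has norm $1$. As $\ell$ is ramified, it is a unit at $\ell$ and its residue class has square $1$. Its square therefore lies in the group of principal units, which is a pro-$\ell$ group. Since $b_i$ is even and tends to $0$ in $\Z_\ell$, the claim follows.

The group $\PGL_2(\F_p)$ is transitive on $k_1-\F_p$. By Lemma \ref{pgl}, there is a Belyi self-map $\beta_0$ over $\Q$, transparent off $\F_p$, such that $\tau(\tau(\ol{\beta_0(\alpha)}))$ has trace zero. By the first limit in (\ref{limits}), we can choose $i$ such that $u=\theta_i(\beta_0(\alpha))$ satisfies $|u/u^*-1|_\ell<\eta$ for all $\ell\mid M$. By (\ref{limits}) for this $u$, the map $\beta=\theta_{i'}\circ\theta_i\circ\beta_0$ has the required properties when $i'$ is large.
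\end{proof}

\begin{prop}\label{levelone}
Theorem \ref{descent} holds for $j=1$.
\end{prop}
\begin{proof}
Let $A=\{\alpha\}$. Write
\[ P=(x-\alpha)(x-\alpha^*)=x^2-tx+s,\qquad \varepsilon=\alpha-1,\qquad \rho=\varepsilon^*/\varepsilon. \]
By Lemmas \ref{compose} and \ref{approx}, we may assume that $\bar t=0$, and that $(\varepsilon,\rho)$ is as close as we like to $(0,1)$ at every prime $\ell\mid M$. Since $\bar P$ is irreducible over $\F_p$, both $s$ and $P(1)$ are $p$-adic units. Consider the rational numbers
\begin{equation}\label{three}
\begin{gathered}
\kappa=-\frac{P'(1)}{P(1)}=\frac{1+\rho}{\varepsilon^*},\qquad
x_0=\frac{s(t-2)}{2s-t}=\frac{s(1+\rho)}{1+\rho+2\varepsilon^*},\\
\omega=-\frac{s(\alpha-\alpha^*)^2}{(2s-t)^2}=-\frac{s(1-\rho)^2}{(1+\rho+2\varepsilon^*)^2}.
\end{gathered}
\end{equation}
As $(\varepsilon,\rho)$ tends to $(0,1)$ in the $\ell$-adic topology, $(\kappa,x_0,\omega)$ tends to $(\infty,1,0)$. So we may assume that
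\begin{equation}\label{small}
|1/\kappa|_\ell\leq|M|_\ell,\qquad |x_0|_\ell=1,\qquad |\omega|_\ell\leq|M|_\ell\qquad\text{for all }\ell\mid M.
\end{equation}
At $p$, the numbers $\kappa=(t-2)/P(1)$ and $\kappa+2=(2s-t)/P(1)$ are units, and $\bar x_0=-1$.

Write $\kappa=a/c$ in lowest terms with $c>0$. By (\ref{small}), $M$ divides $c$, and so $a$ is prime to $M$. After multiplying $a$ and $c$ by a positive integer prime to $p$, we have
\[ a\equiv1,\quad c\equiv0\pmod M,\qquad p\nmid ac(a+2c). \]
Define
\[ f(x)=x^a\bigl(P(x)/P(1)\bigr)^c\in\Q(x). \]
This function is good, because $P(0)$ and $P(1)$ are $p$-adic units and $p\nmid a$. It maps $\mcB$ into $\mcB$ and $\alpha$ to $0$. Moreover, $\bar f(x)=x$ for all $x\in k-\{0,\bar\alpha,\bar\alpha^*\}$.

The critical points of $f$ outside $\{0,\infty,\alpha,\alpha^*\}$ are the roots of
\[ Q=aP+cxP'=(a+2c)x^2-(a+c)tx+as. \]
By the choice of $\kappa$, one root is $1$. The other is $as/(a+2c)=x_0$. Hence $\Br(f)\subset\mcB\cup\{\lambda\}$, where $\lambda=f(x_0)\in\Q$ and $\bar\lambda=\bar x_0=-1$. We compute $Q(\alpha)Q(\alpha^*)$ in two ways and find
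\[ (a+2c)^2P(1)P(x_0)=c^2s\,P'(\alpha)P'(\alpha^*)=-c^2s(\alpha-\alpha^*)^2. \]
Since $(a+2c)/c=(2s-t)/P(1)$, this says that $P(x_0)/P(1)=\omega$. Thus $\lambda=x_0^a\omega^c$. By (\ref{small}), the numerator of $\lambda$ is divisible by $M$.

It follows, by scaling as before, that $\lambda=a_1/(a_1+b_1)$ for integers $a_1$ and $b_1$ with $(a_1,b_1)\equiv(0,1)\pmod M$ and $p\nmid a_1b_1(a_1+b_1)$. The map $\psi_{a_1,b_1}$ sends $\lambda$ to $1$. Therefore $\psi_{a_1,b_1}\circ f$ is a Belyi self-map over $\Q$ which sends $\alpha$ into $\mcB$. By (\ref{psi}), it is transparent off $Y(A)$.
\end{proof}

\subsection{Points of higher level}
We now exchange a point of level $j$ for two points of level $j-1$.

\begin{prop}\label{exchange}
Let $2\leq j\leq m$ and let $\{\alpha\}$ be of level $j$. After replacing $\alpha$ by its image under an automorphism of $\PP^1$ which permutes $\mcB$, there are a good polynomial $f\in F_{j-1}[x]$ and a set $A'$ of level $j-1$ such that:
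\begin{enumerate}
\item $f$ fixes $0$, $1$ and $\infty$;
\item $f(\alpha)\in A'$ and $\Br(f)\subset\mcB\cup A'$;
\item $\bar f(x)=x$ for all $x\in k-\{\bar\alpha,\bar\alpha^*\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $r=\#k_{j-2}$ and
\[ y=\frac12\left(\frac1{\bar\alpha}+\frac1{\bar\alpha^*}\right)\in k_{j-1}. \]
We first arrange that
\begin{equation}\label{ycond}
y\notin k_{j-2},\qquad y^r\neq2y.
\end{equation}
Let $\iota$ be the involution of $\PP^1_{\Fbar_p}$ with fixed points $\bar\alpha$ and $\bar\alpha^*$. Then $\iota(0)=1/y$. If $\iota$ mapped all three points of $\mcB$ into $\PP^1(k_{j-2})$, it would be defined over $k_{j-2}$. Its fixed points would then lie in $k_{j-1}$, which they do not. So, after permuting $\mcB$, we have $y\notin k_{j-2}$. If $y^r=2y$, we replace $\alpha$ by $\alpha/(\alpha-1)$. This replaces $y$ by $1-y$, and $(1-y)^r=1-2y\neq2(1-y)$. Thus we may assume (\ref{ycond}).

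Let $P=(x-\alpha)(x-\alpha^*)\in O_{j-1}[x]$. Its reduction is irreducible over $k_{j-1}$, and $\bar P'(0)=-2y\bar P(0)\neq0$. Choose positive integers $n$ and $c$ with
\[ (n,c)\equiv(1,0)\pmod M,\qquad (n,c)\equiv(-1,1)\pmod p. \]
Define two elements of $O_{j-1}$ by
\[ z=\frac{nP(0)}{cP'(0)},\qquad w=\frac{2cz-(n+c)P'(0)}{n+2c}. \]
Then $\bar z=1/(2y)$ and $\bar w=1/y$, and
\[ nP+c(x-z)P'=(n+2c)\,x\,(x-w). \]
Let $h=(x-z)^nP^c$. By Lemma \ref{basic}, the element $h(1)-h(0)$ reduces to $1$, and
\[ f=\frac{h-h(0)}{h(1)-h(0)} \]
is a good polynomial satisfying (1) and (3). Put $A'=\{f(z),f(w)\}\subset O_{j-1}$. We have $f(\alpha)=f(z)$, and the branch points of $f$ are among $\infty$, $f(z)$, $f(0)=0$ and $f(w)$. This proves (2). By (3), the reductions of $f(z)$ and $f(w)$ are $1/(2y)$ and $1/y$. By (\ref{ycond}), these two elements and their $r$-th powers are four distinct elements. Hence $A'$ is of level $j-1$.
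\end{proof}

\noindent\emph{Proof of Theorem \ref{descent}.}
We use induction on $j$, starting with Proposition \ref{levelone}. Let $j\geq2$. By Lemma \ref{compose}, we may assume that $A=\{\alpha\}$ and that $f$ and $A'$ are as in Proposition \ref{exchange}. By induction, there is a Belyi self-map $\beta\in F_{j-2}(x)$ which maps $A'$ into $\mcB$ and is transparent off $Y(A')\subset k_{j-1}$. Then $\beta\circ f\in F_{j-1}(x)$ is a Belyi self-map. It sends $\alpha$ into $\mcB$ and is transparent off $Y(A)$. \qed

\section{Belyi maps on arithmetic surfaces}

In this section we pass from points of $F$ to algebraic points, and then from the projective line to an arbitrary curve.

\subsection{Making the branch points rational}\label{rational}
Let $N$ be a positive integer. We suppose that the data of Section \ref{setup} satisfy
\begin{equation}\label{large}
\#k_{m-1}>6N^2,\qquad k\text{ contains every extension of }k_m\text{ of degree at most }N.
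\end{equation}

\begin{defn}
A \emph{configuration} is a pair $(B,Z)$ of disjoint finite $\Gal(\Qbar/F)$-stable subsets of $\PP^1(\Qbar)$ such that $\infty\in B$, the union $B\cup Z$ is separated, and its reduction lies in $\PP^1(k)$. Its \emph{size} is $\#(B\cup Z)$.
\end{defn}

The next lemma lowers the number of irrational points by forcing one critical point to be rational. Steps of this kind occur in characteristic zero in \cite[Lemma 1.2]{Buo} and the work cited there.

\begin{lem}\label{step}
Let $(B,Z)$ be a configuration of size at most $2N$. Suppose that the number $D$ of points of $B$ outside $\PP^1(F)$ satisfies $0<D\leq N$. Then there is a good polynomial $h\in F[x]$ such that $(h(B)\cup\Br(h),h(Z))$ is a configuration whose size is larger by one, and such that $h(B)\cup\Br(h)$ has at most $D-1$ points outside $\PP^1(F)$.
\end{lem}
\begin{proof}
Put $\Omega=B\cup Z$, and let $I$ be the set of the $D$ points in question. Note that $D\geq2$. Since $\Omega$ is separated and contains $\infty$, the polynomial $P=\prod_{\alpha\in I}(x-\alpha)$ lies in $O_m[x]$, and $\bar P$ has distinct roots. Put $\nu=-1$ if $D\equiv-1\pmod p$, and put $\nu=1$ otherwise. In both cases $p\nmid D+\nu$. Hence
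\[ \phi=x+\nu\frac{\bar P}{\bar P'}=\frac{x\bar P'+\nu\bar P}{\bar P'}\in k_m(x) \]
has degree $D$ and fixes $\infty$. Its derivative is $1+\nu-\nu\bar P\bar P''/\bar P'^2$. If $\nu=1$, the derivative takes the value $2$ at the roots of $\bar P$. If $\nu=-1$, it is non-zero because the coefficient of $x^{D-2}$ in $\bar P''$ is $D(D-1)=2$. So $\phi$ is separable, and it has fewer than $2D$ branch points.

The set $\Xi=\bar\Omega\cup\phi(\bar\Omega)\cup\Br(\phi)$ has at most $6N$ elements, so $\phi^{-1}(\Xi)$ has at most $6N^2$. By (\ref{large}), there is a $w\in O_m$ with $\phi(\bar w)\notin\Xi$. In particular $\phi(\bar w)\neq\infty$, and $P'(w)$ is a unit. Choose positive integers $n$ and $c$ with $(n,c)\equiv(1,0)\pmod M$ and $(n,c)\equiv(\nu,1)\pmod p$. Put
\[ z=w+\frac{nP(w)}{cP'(w)},\qquad h=(x-z)^nP^c,\qquad Q=nP+c(x-z)P'. \]
Then $Q(w)=0$, and $\bar z=\phi(\bar w)$ does not lie in $\Xi$.

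The polynomial $Q$ has degree $D$ and its leading coefficient is a unit. The roots of $\bar Q$ form the fibre $\phi^{-1}(\bar z)$. They are distinct because $\bar z\notin\Br(\phi)$, and they lie outside $\bar\Omega$ because $\bar z\notin\phi(\bar\Omega)$. They differ from $\bar z$ because $\bar Q(\bar z)=\nu\bar P(\bar z)\neq0$. By (\ref{large}), they lie in $k$. Let $C$ be the set of roots of $Q$. We have shown that
\[ \Omega'=(\Omega-I)\cup\{z\}\cup C \]
is a separated set with $\#\Omega+1$ elements, whose reduction lies in $\PP^1(k)-\bar I$.

By Lemma \ref{basic}, $h$ is good, and $\bar h$ acts on $\bar\Omega'$ as a translation. So $h$ maps $\Omega'$ bijectively onto a separated set with reduction in $\PP^1(k)$. Since $h(I)=\{0\}=\{h(z)\}$, this set is the disjoint union of $h(Z)$ and
\[ h(B)\cup\Br(h)=h\bigl((B-I)\cup\{z\}\cup C\bigr). \]
The only points of the latter set which can lie outside $\PP^1(F)$ are the images of the $D-1$ points of $C-\{w\}$.
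\end{proof}

\begin{thm}\label{line}
Assume \textup{(\ref{large})}, and let $(B,Z)$ be a configuration of size at most $N$. Then there is a good function $\varphi\in F(x)$ such that $\Br(\varphi)\cup\varphi(B)\subset\mcB$ and $\bar\varphi(\bar Z)\cap\mcB=\emptyset$.
\end{thm}
\begin{proof}
After fewer than $N$ applications of Lemma \ref{step}, we reach a configuration $(B_1,Z_1)$ of size at most $2N$ with $B_1\subset\PP^1(F)$. Let $h$ be the composition of the maps used, so that $\Br(h)\cup h(B)\subset B_1$ and $h(Z)=Z_1$.

Put $r=\#k_{m-1}$. We look for a $t\in O_m$ such that
\[ \bar x+\bar t\notin k_{m-1},\qquad \bar x+\bar t\neq(\bar y+\bar t)^r \]
for all finite points $x\in B_1\cup Z_1$ and $y\in B_1$. These are at most $6N^2$ conditions, and each excludes at most $r$ values of $\bar t$. Since $\#k_m=r^2>6N^2r$, such a $t$ exists.

The set $A=\{y+t: y\in B_1,\ y\neq\infty\}$ is then of level $m$, and $\bar Z_1+\bar t$ is contained in $k-Y(A)$. Let $\beta$ be the map given by Theorem \ref{descent} for $A$, and put $\varphi=\beta\circ(h+t)$. Then $\varphi$ is good and $\Br(\varphi)\cup\varphi(B)\subset\mcB$. On $\bar Z_1+\bar t$ the map $\bar\beta$ agrees with an element of $\PGL_2(\F_p)$, so it takes no value in $\PP^1(\F_p)$ there.
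\end{proof}

\subsection{Simply branched pencils}
The following lemma is a marked version of a result of Fulton \cite[Proposition 8.1]{Ful}.

\begin{lem}\label{pencil}
Let $C$ be a smooth curve of genus $g$ over $\Fbar_p$, let $T\subset C$ be a finite set, and let $\mcL$ be a line bundle of degree $d\geq2g+3$. For all $(s_0,s_1)$ in a dense open subset of $H^0(C,\mcL)^2$, the function $\pi=s_0/s_1$ has the following property.
\begin{itemize}
\item[$(*)$] It is separable of degree $d$, and its ramification indices are at most $2$. The set $R$ of its ramification points is disjoint from $T$. On $R\cup T$ it is injective and has no pole.
\end{itemize}
\end{lem}
\begin{proof}
By Riemann--Roch, an effective divisor of degree at most $4$ imposes independent conditions on $|\mcL|$. Consider the members of $|\mcL|$ which contain a divisor of one of the forms
\[ 3x,\qquad 2x+2y,\qquad 2x+t,\qquad t+t'\qquad(x,y\in C,\ t,t'\in T). \]
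They form a closed subset of codimension at least $2$, so a general pencil contains none of them. A general pencil also has no base point, and a general member is reduced and disjoint from $T$. Since $p\geq3$ and no fibre of $\pi$ has a point of multiplicity at least $3$, the map $\pi$ is separable. The remaining assertions follow directly.
\end{proof}

\subsection{Proof of the main results}\label{proofs}
\mbox{}

\noindent\emph{Proof of Theorem \ref{main2}.}
Let $g$ be the genus of the fibres of $\mcX$, and put $T=S\cup Z$. Choose a line bundle $\mcL$ on $\mcX$ of degree $d\geq2g+3$ on the fibres. The module $H^0(\mcX,\mcL)$ is free and its formation commutes with base change. By Lemma \ref{pencil}, on each closed fibre property $(*)$ holds outside the zero set of a non-zero polynomial in the coordinates of $(s_0,s_1)$. Let $\delta$ bound the degrees of these finitely many polynomials, and put
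\[ N=1+[K:\Q]\,(2d+2g-2+\deg T). \]
Choose $m$ and $k$ such that (\ref{large}) holds and $\#k_m>\delta$. Let $F$ be given by Lemma \ref{fields}, and put $L=KF$. Then $[L:K]$ is a power of $2$, and $p$ is unramified in $L$. From now on we work over $O_{L,p}$.

Every residue field of $O_{L,p}$ has more than $\delta$ elements. By the Chinese remainder theorem, there are sections $s_0$ and $s_1$ of $\mcL$ which satisfy $(*)$ on every closed fibre. They define a finite morphism $\pi:\mcX\to\PP^1$ over $O_{L,p}$. Its ramification divisor $R$ contains no fibre, and the closed fibres of $R$ are reduced because $p$ is odd. Hence $R$ is finite \'etale of degree $2d+2g-2$, and it is disjoint from $T$.

For an $F$-embedding $\sigma:L\to\Qbar$, let $\Omega_\sigma\subset\PP^1(\Qbar)$ be the image of $R\cup T$ under the base change of $\pi$ along $\sigma$. By $(*)$, the set $\Omega_\sigma\cup\{\infty\}$ is separated, and distinct points of $R\cup T$ have distinct finite images. There are at most $[K:\Q]$ such embeddings. If we replace $\pi$ by $\pi+t$ with $t\in O_{L,p}$, then $\Omega_\sigma$ is translated by $\sigma(t)$. Since $O_{L,p}$ is \'etale over $O_m$, distinct embeddings $\sigma$ and $\tau$ induce distinct $k_m$-linear maps $O_{L,p}/p\to\Fbar_p$. So the condition that a given point of $\Omega_\sigma+\sigma(t)$ and a given point of $\Omega_\tau+\tau(t)$ have the same reduction defines a proper, possibly empty, affine subspace of $O_{L,p}/p$. There are at most $N^2<\#k_m$ such subspaces, so they do not cover. We may therefore assume that the sets $\Omega_\sigma$ have pairwise disjoint reductions.

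Let $B$ consist of $\infty$ and the images of $R\cup S$ for all $\sigma$. Let $Z'$ consist of the images of $Z$ for all $\sigma$. These sets are disjoint and $\Gal(\Qbar/F)$-stable, and their union is separated and has at most $N$ elements. The reductions of its points have degree at most $N$ over $k_m$, so they lie in $\PP^1(k)$. Thus $(B,Z')$ is a configuration of size at most $N$. Let $\varphi$ be the function given by Theorem \ref{line}, and put $f=\varphi\circ\pi$.

The morphism $f$ is finite and its closed fibres are separable. Its generic fibre is a Belyi map, so $f$ is \'etale over $U$ by Lemma \ref{purity}. It maps $S$ into $\mcB$, since it does so on the generic fibre and $S$ is flat. Finally, $p$ is inert in $F$, so every maximal ideal of $O_{L,p}$ is induced by $v$ and some $\sigma$. Since $\bar\varphi(\bar Z')$ does not meet $\mcB$, every closed point of $Z$ is mapped into $U$. Hence $f(Z)\subset U$. \qed

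\medskip
\noindent\emph{Proof of Theorem \ref{main}.}
Proposition \ref{necessary} shows that (1) implies (2). Theorem \ref{main2} shows that (2) implies (1). \qed

\section{Applications}

We now prove the two applications stated in the introduction.

\subsection{The Galois action}
\mbox{}

\noindent\emph{Proof of Theorem \ref{galois}.}
By Proposition \ref{necessary}, the group $\Gal(\Qbar/\Q^{(p)})$ acts trivially. Let $\sigma\in\Gal(\Qbar/\Q)$ be non-trivial on $\Q^{(p)}$, and choose an algebraic integer $\theta\in\Q^{(p)}$ with $\sigma(\theta)\neq\theta$. Choose an integer $j_0$ which is not congruent to $0$ or $1728$ modulo $p$, and put $j=j_0+p\theta$. The elliptic curve
\[ y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728} \]
has invariant $j$ and discriminant $j^2/(j-1728)^3$. It is therefore smooth over $O_{\Q(\theta),p}$. By Theorem \ref{main}, it carries a Belyi map with good reduction at $p$. Since $\sigma(j)\neq j$, this map is not isomorphic to its conjugate under $\sigma$. \qed

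\subsection{Truncated Witt vectors}
We need the following special case of a theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}.

\begin{thm}[Moret-Bailly]\label{mb}
Let $H$ be a smooth geometrically connected variety over $\Q$, let $E/\Q_p$ be a finite Galois extension, and let $V\subset H(E)$ be a non-empty open subset stable under $\Gal(E/\Q_p)$. Then there are a number field $K$ and a point of $H(K)$ such that every embedding $K\to\overline{\Q}_p$ has image in $E$ and takes this point into $V$.
\end{thm}

\noindent\emph{Proof of Theorem \ref{witt}.}
Let $C$ be a smooth curve of genus $g$ over $W/p^n$. There are a smooth quasi-projective $\Z$-scheme $H$ with geometrically connected generic fibre and a smooth curve over $H$ whose pull-back along some $x\in H(W/p^n)$ is $C$. For $g=0$ take $H=\Spec\Z$. For $g=1$ take the scheme of non-singular Weierstrass equations. For $g\geq2$ take the Hilbert scheme of smooth tricanonical curves \cite{DM}.

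The point $x$ is defined over $O_E/p^n$ for a finite unramified extension $E/\Q_p$. Let $V$ be the set of points of $H(O_E)$ which are congruent modulo $p^n$ to a Galois conjugate of $x$. This set is open and Galois stable, and it is non-empty because $H$ is smooth. Theorem \ref{mb} gives a number field $K$ in which $p$ is unramified and a point of $H(O_{K,p})$. Some homomorphism $O_{K,p}\to W$ takes this point to a lift of $x$.

Apply Theorem \ref{main2} to the corresponding smooth curve over $O_{K,p}$. As $p$ is unramified in $L$, the homomorphism extends to $O_{L,p}\to W$. By base change we obtain a lift of $C$ to $W$ together with a finite morphism to $\PP^1_W$ which is \'etale over $U$. By Theorem \ref{groth}, the special fibre of this morphism is a tame three-point cover, and the morphism is its lift. \qed

\section{The prime two}\label{sectwo}

A map whose ramification indices are all odd determines a square root of the canonical bundle. Schr\"oer used this to exclude tame maps over imperfect fields of characteristic two; see \cite{Sch} and \cite[Section 3]{KLW}. We use the same square root in mixed characteristic.

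\medskip
\noindent\emph{Proof of Proposition \ref{two}.}
Let $E$ be the curve in question. It has discriminant $-433$ and invariant $j=-1/433$, so it has good ordinary reduction at $2$. Suppose that $E$ has a Belyi map with good reduction at $2$. Let $W$ be the ring of Witt vectors of $\Fbar_2$, and put $K_0=W[1/2]$. As in the proof of Proposition \ref{necessary}, Theorem \ref{groth} gives a model $f:\mcX\to\PP^1_W$ of this map with $\mcX$ smooth. Its cusps are sections with odd ramification indices. The Jacobian $J$ of $\mcX$ is an elliptic curve over $W$ with invariant $j$.

The differential $df$ does not vanish identically on the special fibre. Its order at each cusp is even, and it has no other zeros or poles. So its divisor is $2D$ for a divisor $D$ supported on sections. As $\Omega^1_{\mcX/W}$ is trivial, the class of $D$ lies in $J(W)[2]$.

We claim that this class has non-trivial reduction. Otherwise $d\bar f=u^2\omega$, where $u$ is a non-zero function on the special fibre and $\omega$ is a non-zero regular differential. Applying the Cartier operator $\mathcal C$ gives $0=u\,\mathcal C(\omega)$. This is impossible on an ordinary curve.

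The kernel of reduction in $J[2]$ has order two and is Galois stable, so it is rational over $K_0$. Together with the class of $D$ it generates $J[2]$. Now $J_{K_0}$ is a quadratic twist of $E_{K_0}$, and quadratic twisting does not change the $2$-torsion. Hence all of $E[2]$ is rational over $K_0$, and the discriminant $-433$ is a square in $K_0$. But $-433\equiv3\pmod4$, so $\Q_2(\sqrt{-433})$ is ramified over $\Q_2$. This is a contradiction. \qed

\end{document}
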